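# Equidistribution at the essential minimum on curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that elliptic curves whose Faltings height tends to its essential minimum equidistribute at every place. The same holds on every curve in $\mathcal A_g$, for the Néron–Tate height on every curve in an abelian variety, and for the Zhang–Zagier height. We also prove that the Schur–Siegel–Smyth trace problem has a unique optimal measure, whose energy is zero. For the limit law of the successive minima of the Petersson norm on cusp forms, we identify the upper edge at every level. At level one we compute the law exactly on a half-line carrying $3/\pi$ of its mass.

## 1. Introduction

Let $X$ be a smooth projective geometrically connected curve over a number field $K$. Let $h$ be a height defined at all but finitely many points of $X(\overline K)$. Its *essential minimum* $\operatorname{ess}(h)$ is the infimum of the numbers $t$ such that infinitely many points have height at most $t$. A sequence of distinct points is *small* if its heights tend to $\operatorname{ess}(h)$. We say that *small points equidistribute* if, at each place $v$, the Galois orbits of all small sequences converge weakly to one probability measure on $X_v^{\rm an}$.

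This can fail. For $h_{\rm Weil}(y)+h_{\rm Weil}(2y)$, both the roots of unity and their halves are small.

### Previous results

The theorems of Szpiro–Ullmo–Zhang [SUZ] and Yuan [Y] give equidistribution when Zhang's lower bound for $\operatorname{ess}(h)$ is an equality. Beyond that case, there are results for toric heights [BPRS] and for canonical heights on semiabelian varieties [K]. Ballaÿ and Sombra [BS] unified these in a general criterion, which they applied to toric and dynamical heights. As noted in [BMQS], applying it elsewhere is difficult because the essential minimum is unknown.

For the stable Faltings height $h_F$ of elliptic curves, [BMR] proves
$$-0.748629\le \operatorname{ess}(h_F)\le-0.748622 .$$
Smith [S], Burgos Gil–Menares–Qu–Sombra [BMQS] and Qu–Yang [QYa] characterize the measures that occur as limits of Galois orbits of integral points. This expresses such essential minima as values of linear programs, but does not decide whether the optimal measure is unique. For the trace problem, the uniqueness and the energy of the optimal measure are among the open problems of [OS, §9].

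### New results

**Theorem 1.** *Small points equidistribute for each of the following heights.*

(a) *The pullback of an ample symmetric Néron–Tate height by any nonconstant morphism from $X$ to an abelian variety.*

(b) *The pullback of the stable Faltings height by any nonconstant morphism from an open subset of $X$ to the coarse moduli space $\mathcal A_g$. This includes $h_F$ on the $j$-line.*

(c) *The Zhang–Zagier height $h_{\rm Weil}(y)+h_{\rm Weil}(1-y)$.*

(d) *The integer Chebyshev height of a real interval of length less than $4$, defined in §6.*

In (a), the theorem of [SUZ] covers the case $\operatorname{ess}(h)=0$. That case never occurs for a curve of genus at least two in its Jacobian [U].

Let $\lambda_{\rm SSS}$ be the least limit of $\operatorname{tr}(y_n)/\deg y_n$ along sequences of distinct totally positive algebraic integers.

**Theorem 2.** *There is exactly one probability measure $\mu$ on $[0,\infty)$ such that*
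$$\int x\,d\mu\le\lambda_{\rm SSS},\qquad \int\log|P|\,d\mu\ge0\quad\text{for all }0\ne P\in\mathbb Z[x].$$
*It satisfies $\iint\log|x-y|\,d\mu\,d\mu=0$. Every sequence of distinct totally positive algebraic integers with mean trace tending to $\lambda_{\rm SSS}$ equidistributes to $\mu$.*

Our starting point was the dual problem of short sections. Let $\Gamma\subset{\rm PSL}_2(\mathbb Z)$ have finite index, and let $\mu_{k,i}$ be the successive minima of the Petersson norm on integral cusp forms of weight $12k$. Chinburg–Guignard–Soulé [CGS] at level one, and Purohit [P] in general, proved that the numbers $-k^{-1}\log\mu_{k,i}$ have a limit law $\nu_\Gamma$. They showed that its support is bounded above and unbounded below. We use the pointwise norm $|f|(4\pi y)^{6k}$ of [P] and normalize $h_F$ as in [BMR].

**Theorem 3.** (a) *For every $\Gamma$, the maximum of the support of $\nu_\Gamma$ is $\lambda=12\operatorname{ess}(h_F)$, and*
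$$\limsup_{s\downarrow0}\ \nu_\Gamma([\lambda-s,\lambda])/s=\infty.$$

(b) *For $\Gamma={\rm PSL}_2(\mathbb Z)$, with the model $\mathbb P^1_{\mathbb Z}$,*
$$\nu_\Gamma((-\infty,x])=12\,e^{x/6-1}\qquad\text{for }x<6-6\log4\pi .$$

### Method

We take sections that almost certify the essential minimum and pass to the limit of their divisors. If the limit divisor is sufficiently spread out, small discs around its points give nef divisors that force equidistribution. Otherwise it is a countable sum of points with very rapidly decreasing weights, and its potential attains its minimum on a nonpolar set (§3).

The derivative of this potential is then a Borel series, which has a unique continuation property (§4). A form of Schwarz reflection shows that such a potential cannot exist for flat or Siegel metrics (§5).

The value of the essential minimum is never needed. The proof does not give formulas for the limit measures in Theorems 1 and 2.

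## 2. Conventions and cited results

Put $n_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$ and normalize $dd^c\log|z|=\delta_0$. For a function $u$ on $X(\mathbb C_v)$, write $u[y]$ for its average over the Galois orbit $O(y)$.

An adelic divisor $\overline Q=(Q,(g_v))$ may have rational coefficients. Its height off the support is $h_{\overline Q}(y)=\sum_v n_vg_v[y]$. It is *nef* if it is semipositive and $h_{\overline Q}\ge0$. We write $\overline Q+c$ for the result of adding a constant to an archimedean Green function so that heights increase by $c$.

We write $\overline Q\le\overline N+\beta$ if $g_{Q,v}\le g_{N,v}+\beta_v$ for constants $\beta_v$, almost all zero, with $\sum n_v\beta_v\le\beta$. This implies $Q\le N$.

We use two results from Arakelov theory.

**(D)** (Ballaÿ [Ba]; Qu–Yin [QYi] without semipositivity.) Let $\overline L$ be an ample line bundle with a continuous adelic metric, and let $t<\operatorname{ess}(h_{\overline L})$. Then some nonzero $s\in H^0(X,L^k)$, with $k\ge1$, satisfies
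$$\sum_vn_v\log\sup\|s\|_v\le-kt.$$

**(Y)** Let $\overline T$ be a difference of nef adelic divisors whose underlying divisor is zero. There is $c=c(\overline T)\geq 0$ such that, for every nef $\overline Q$ of degree $q>0$ and every $t>0$,
$$\operatorname{ess}(h_{\overline Q+t\overline T})\ge\frac{2t\,\overline Q\cdot\overline T-ct^2}{2q}.$$
This follows from Minkowski's theorem and Yuan's inequality $\widehat{\rm vol}_\chi(\overline A-\overline B)\ge\overline A^2-2\overline A\cdot\overline B$ for nef $\overline A,\overline B$. See [Y] and the introduction of [BS].

### Tame heights

Let $L$ be ample. Replacing it by a power, embed $X$ in projective space by $L$, and put $d=\deg L$. Let $d_v\le1$ be the chordal distance. Let $\|\cdot\|_{0,v}$ be the standard metrics, Fubini–Study at infinity. Let $h_0\ge0$ be their height, and put $H=1+h_0$.

Fix a finite Galois-stable set $\Sigma\subset X(\overline K)$, with the convention $d_v(\cdot,\emptyset)=1$. We call the metrics $e^{-\varphi_v}\|\cdot\|_{0,v}$ and their height $h=h_0+\sum n_v\varphi_v[\cdot]$ *tame* if the following hold.

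* **(T1)** Almost all $\varphi_v$ vanish. Each $\varphi_v$ is continuous on $X_v^{\rm an}$, except that at archimedean places it may have singularities of size $o(\log 1/d_v(\cdot,\Sigma))$ along $\Sigma$.
* **(T2)** There are $C$ and $0<\theta\le1$ such that, for all small $r$, the inequality $d_v(x,y)\le r\,d_v(x,\Sigma)$ implies $|\varphi_v(x)-\varphi_v(y)|\le Cr^\theta$.

Hölder metrics are tame with $\Sigma=\emptyset$. Below, $C$ and $c$ denote positive constants depending only on the fixed data.

Liouville's inequality gives
$$\sum_vn_v\log\frac1{d_v(\cdot,\Sigma)}[y]\le CH(y)\qquad(y\notin\Sigma).\tag{1}$$
Hence a tame height satisfies $H/2-C\le h\le2H+C$. In particular, $\limsup H(y_n)\le C$ for every small sequence.

## 3. A dichotomy for tame heights

Fix a tame height $h$ and put $\lambda=\operatorname{ess}(h)$. For an adelic divisor $\overline Q$, set
$$\ell(\overline Q)=\sup_{(y_n)\text{ small for }h}\ \limsup_n h_{\overline Q}(y_n).$$

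### Almost optimal sections

Let $\varphi_{m,v}$ be the truncation of $\varphi_v$ to $[-m,m]$. It defines continuous metrics $\|\cdot\|_{m,v}$ and a height $h_m$. Condition (T2) holds uniformly in $m$, and for large $m$
$$|\varphi_v-\varphi_{m,v}|\le\varepsilon_m\log\frac1{d_v(\cdot,\Sigma)},\qquad 0<\varepsilon_m\to0 .$$
By (1), $|h-h_m|\le C\varepsilon_mH$, so $\operatorname{ess}(h_m)\to\lambda$.

After enlarging the null sequence $\varepsilon_m$, (D) gives sections $s_m$ of $L^{k_m}$ with
$$\sum_vn_v\log\sup\|s_m\|_{m,v}\le-k_m(\lambda-\varepsilon_m).\tag{2}$$
Define $\overline N_m=(N_m,(F_{m,v}))$ by
$$N_m=\frac{\operatorname{div}s_m}{k_m}=\sum_{x\in X(\overline K)}a_m(x)\,x,\qquad F_{m,v}=-\frac1{k_m}\log\frac{\|s_m\|_{m,v}}{\sup\|s_m\|_{m,v}}\ge0.$$
Then $h_{\overline N_m}\le h_m-\lambda+\varepsilon_m$. Enlarging $\varepsilon_m$ again, we have
$$\ell(\overline N_m)\le\varepsilon_m.\tag{3}$$

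Since $X(\overline K)$ is countable, we may pass to a subsequence on which $a_m(x)\to a(x)$ for every $x$. The function $a$ is Galois invariant, and $\sum a(x)\le d$.

### Disc divisors

Let $S$ be a finite set of places containing the archimedean ones. Choose it so that, outside $S$, $\varphi_v=0$ and the embedded curve has good reduction. Choose $r_0\le1/8$ so small that (T2) holds for $r\le4r_0$ and that, for $v\in S$, all balls in $X(\mathbb C_v)$ of radius at most $4r_0$ are analytic discs.

For $x\notin\Sigma$ and $0<r\le4r_0$, let $B_v(x,r)$ be the open ball about $x$ of radius $r\,d_v(x,\Sigma)$ if $v\in S$. If $v\notin S$, let it be the residue disc of $x$. Let $G_v(x,r;\cdot)\ge0$ be the Green function of this disc with pole $x$, extended by zero. Thus
$$G_v(x,r;y)=\begin{cases}\log^+\dfrac{r\,d_v(x,\Sigma)}{d_v(x,y)}+O(1),&v\in S,\\[2mm]-\log d_v(x,y),&v\notin S.\end{cases}\tag{4}$$

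Let $\overline E_{x,r}$ be the average of the pairs $(x',(G_v(x',r;\cdot))_v)$ over $x'\in O(x)$. It is an adelic divisor of degree one. It is semipositive, because its curvature is a positive measure on the boundaries of the discs.

**Lemma 4.** *For $x\notin\Sigma$ and $0<r\le r_0$:*

(a) *The height of $\overline E_{x,r}$ is nonnegative off $O(x)$. On $O(x)$ it is at least $-C(H(x)+\log\frac1r)/|O(x)|$.*

(b) *$\ell(\overline E_{x,r})\ge cH(x)-C\log\frac1r$.*

(c) *$\sum_{x\notin\Sigma}a_m(x)G_v(x,r;\cdot)\le F_{m,v}+Cr^\theta\mathbf 1_{v\in S}$.*

*Proof.* Give the diagonal $\Delta\subset X\times X$ Green functions equal to $-\log d_v+O(1)$ for $v\in S$ and to $-\log d_v$ otherwise. Let $h_\Delta$ be the resulting height.

(a) Nonnegativity off $O(x)$ follows from $G_v\ge0$. At $x$, the conjugates $x'\ne x$ also contribute nonnegatively. For the remaining term, work over $K(x)$. At places over $S$, the function $G_v(x,r;\cdot)$ differs from the Green function of $\Delta|_{\{x\}\times X}$ by at most
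$$\log\frac1r+\log\frac1{d_v(x,\Sigma)}+C.$$
At the other places the two agree. Now use (1) and $|h_\Delta(x,x)|\le CH(x)$.

(b) We have $d_v(y,\Sigma)\le(2/r)\max(d_v(x,y),\,r\,d_v(x,\Sigma))$. So, for $v\in S$, (4) gives
$$G_v(x,r;y)\ge-\log d_v(x,y)-\log\frac1r-\log\frac1{d_v(y,\Sigma)}-C.$$
The class $\Delta-\frac1{2d}{\rm pr}_1^*L$ is relatively ample for ${\rm pr}_2$. It becomes ample on adding a large multiple of ${\rm pr}_2^*L$. Hence $h_\Delta(x,y)\ge cH(x)-CH(y)$. Averaging over conjugates and using (1), we get
$$h_{\overline E_{x,r}}(y)\ge cH(x)-CH(y)-C\log\tfrac1r.$$
Let $y$ run through a small sequence.

(c) The left side vanishes on $\Sigma$, so fix $y\notin\Sigma$. Every disc $B_v(x,r)$ containing $y$ lies in $B=B_v(y,4r)$. Trivialize $L$ on $B$ by a homogeneous coordinate of maximal modulus at $y$, so that $s_m$ becomes an analytic function $f$. By (T2), there is a function $u=-k_m^{-1}\log|f|+\text{const}$ on $B$ with
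$$0\le F_{m,v}\le u\le F_{m,v}+Cr^\theta\mathbf 1_{v\in S}.$$
The Schwarz lemma, archimedean or not, gives $u\ge\sum_{x\in B}a_m(x)G_B(x;\cdot)$, where $G_B$ is the Green function of $B$. Green functions increase with the domain, so evaluation at $y$ proves (c). ∎

By (c) and (3),
$$a_m(x)\,\ell(\overline E_{x,r})\le\varepsilon_m+Cr^\theta.\tag{5}$$
Together with (b), this gives
$$a_m(x)H(x)\le C\big(a_m(x)\log\tfrac1r+r^\theta+\varepsilon_m\big).\tag{6}$$

### The dichotomy

Potentials below are represented by functions that, off a finite set, are locally the sum of a continuous and a superharmonic function.

**Theorem 5.** *For every tame height, at least one of the following holds.*

**(I)** *For every $M$ there is $\beta>0$ such that, for all large $m$, there is a nef divisor $\overline Q=\sum b(x)\overline E_{x,r(x)}+\mathrm{const}$, a finite sum with $b(x)\ge0$, satisfying*
$$\deg Q\ge M\beta,\qquad \overline Q\le\overline N_m+\beta.$$

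**(II)** *We have $\sum a(x)=d$ and*
$$\sum_{a(x)>0}\frac1{\log(2+1/a(x))}<\infty.\tag{W}$$
*Moreover, at each archimedean place $v$ there is a function $F\ge0$, with nonpolar zero set, such that*
$$dd^cF=c_1(\overline L_v)-\sum a(x)\delta_x .$$

*In case (I), small points equidistribute.*

*Proof.* **Step 1: (I) implies equidistribution.** This step is the variational argument of [SUZ] in the form used in [BS].

Let $\overline T$ be given by a smooth or model function at one place. It is a difference of nef divisors, and such test functions are dense. By (I) and (3), for each $M$ there is a nef $\overline Q$ of degree $q>0$ with $\ell(\overline Q)\le2q/M$. Apply (Y) to $\pm\overline T$ with $t=q/\sqrt M$. Every small sequence then satisfies
$$\limsup_n\Big|h_{\overline T}(y_n)-\frac{\overline Q\cdot\overline T}q\Big|\le\frac{\ell(\overline Q)}t+\frac{ct}{2q}\le\frac{2+c/2}{\sqrt M}.$$
Letting $M\to\infty$ shows that $h_{\overline T}(y_n)$ converges to a limit independent of the sequence.

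**Step 2: if $\kappa=d-\sum a(x)>0$, then (I) holds.** Fix $r\le r_0$ and put
$$A_m=\{x\notin\Sigma:0<a_m(x)\le r\}.$$
Points outside $\Sigma$ with $a_m(x)>r$ have degree at most $d/r$. By (6), their heights are bounded independently of $m$. By Northcott's theorem they lie in a fixed finite set. Therefore $\sum_{A_m}a_m(x)\ge\kappa/2$ for large $m$.

Put $\gamma=r\log\frac1r+r^\theta$. For large $m$ and $x\in A_m$, (6) gives $a_m(x)(H(x)+\log\frac1r)\le C\gamma$. By Lemma 4(a), for a suitable constant $C_1$ the divisor
$$\overline Q=\sum_{x\in A_m}a_m(x)\overline E_{x,r}+C_1\gamma$$
is nef. By Lemma 4(c), $\overline Q\le\overline N_m+C_2\gamma$. Since $\deg Q\ge\kappa/2$ and $\gamma\to0$ as $r\to0$, (I) holds.

**Step 3: if (W) fails, then (I) holds.** For $x\notin\Sigma$ with $a(x)>0$, put
$$r_x=\min(r_0,a(x)^{2/\theta}),\qquad w_x=1/\lceil\log(1/r_x)\rceil .$$
Then $\sum w_x=\infty$. Letting $m\to\infty$ in (6) with $r=r_x$ gives $H(x)\le C\log(1/r_x)$. So, by Lemma 4(a), there is a constant $C_3$ such that
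$$\overline Q_A=\sum_{x\in A}w_x\overline E_{x,r_x}+C_3$$
is nef for every finite Galois-stable set $A$ of such points.

For large $m$ we have $a_m\ge a/2$ on $A$. Lemma 4(c) then gives
$$G_v(x,r_x;\cdot)\le\frac2{a(x)}F_{m,v}+Ca(x)\mathbf 1_{v\in S}\qquad(x\in A).$$
Choose an integer $W\ge\sum_A2/a(x)$. Since $w_x\le1$ and $\sum a(x)\le d$, we obtain
$$\overline Q_A/W\le\overline N_m+C_4/W,$$
with $C_4$ independent of $A$. The ratio of $\deg(Q_A/W)$ to $\beta=C_4/W$ is $\sum_Aw_x/C_4$, which is unbounded. Thus (I) holds.

**Step 4: in the remaining case, (II) holds.** Now (W) holds and $a_m\to a$ in $\ell^1$. Fix an archimedean place $v$, and let $\omega_0$ be the curvature of the standard metric. Choose a Green kernel $\mathcal G\ge0$ with $dd^c\mathcal G(\cdot,x)=\omega_0/d-\delta_x$. Then
$$F_{m,v}=\varphi_{m,v}+\sum a_m(x)\mathcal G(\cdot,x)+c_m$$
for constants $c_m$.

Let $\mu$ be a weak limit at $v$ of the orbits of some small sequence. By (1), $\log d_v(\cdot,\Sigma)$ is $\mu$-integrable. Along the sequence the degrees tend to infinity. By Liouville's inequality, the average of $-\log d_v$ over pairs of distinct conjugates stays bounded. Hence $\mu$ has finite energy and charges no polar set. By (3) and lower semicontinuity,
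$$\int F_{m,v}\,d\mu\le\varepsilon_m/n_v .$$

This bounds $c_m$ above. Integrating $F_{m,v}\ge0$ against $\omega_0$ bounds it below. Pass to a subsequence with $c_m\to c_\infty$, and put
$$F=\varphi_v+\sum a(x)\mathcal G(\cdot,x)+c_\infty.$$
Then $F_{m,v}\to F$ in $L^1(\omega_0)$. So $F\ge0$ almost everywhere, and hence everywhere off $\Sigma$ by taking averages on small discs. Also $F\le\liminf F_{m,v}$ pointwise off $\Sigma$. Fatou's lemma gives $\int F\,d\mu=0$, so the zero set of $F$ is nonpolar. ∎

### A complement on the projective line

Let $g:\mathbb C\to\mathbb R$ be invariant under conjugation, with $g-d\log^+|z|$ Hölder on the sphere for an integer $d\geq1$. Then
$$h_g(y)=g[y]+d\sum_p\log^+|\cdot|_p[y]$$
is a tame height on $\mathbb P^1_{\mathbb Q}$, with $\Sigma=\emptyset$ and $S=\{\infty\}$.

**Lemma 6.** *Suppose (II) holds for $h_g$, with $a$ supported in $\{0,1,\infty\}$. Then the function constructed in Step 4 is*
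$$F=g-a(0)\log|z|-a(1)\log|z-1|-b,\qquad\text{with } b\ge\operatorname{ess}(h_g).$$

*Proof.* Only the inequality needs proof. The function $F_r=F-\sum a(x)G_\infty(x,r;\cdot)$ is continuous on the sphere, and $F_r\le F$. The product formula gives
$$h_g(y)-b=F_r[y]+\sum a(x)h_{\overline E_{x,r}}(y).$$
Pass to the limit along the small sequence defining $\mu$. By (5),
$$\operatorname{ess}(h_g)-b\le\int F\,d\mu+Cr^\theta=Cr^\theta.$$
Let $r\to0$. ∎

## 4. Borel series

The poles of the potential in (II) may be dense. Condition (W) lets us treat its derivative by Fuglede's theory.

The *fine topology* is the coarsest topology making subharmonic functions continuous. A function on a finely open set is *finely holomorphic* if each point has a compact fine neighbourhood on which the function is a uniform limit of rational functions without poles there. We use the following facts from [Fu1, Fu2]; most are also collected in [EEW, §§2–3].

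* **(F1)** The fine topology is locally connected. Ordinary domains are fine domains, and removing a polar set from a fine domain leaves a fine domain. Any union of finely open sets differs from a countable subunion by a polar set.
* **(F2)** Finely holomorphic functions are finely continuous and have finely subharmonic real parts. They are stable under composition and under substitution into holomorphic functions of several variables. On a fine domain, a nonzero one has at most countably many zeros, and a nonconstant one pulls polar sets back to polar sets.
* **(F3)** Fine subharmonicity is a finely local property and is preserved by finite maxima. A bounded function that is finely subharmonic outside a polar subset of an ordinary open set agrees, off that subset, with an ordinary subharmonic function.

**Lemma 7.** *On a compact Riemann surface, let $a\ge0$ be summable and satisfy (W). Put $U=\sum a(x)\mathcal G(\cdot,x)$. There is a polar set $E$, containing the poles, with the following properties in any local coordinate $z$.*

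(a) *The series $f(z)=\sum a(x)/(z-x)$, taken over the poles in a coordinate disc, converges absolutely and is finely holomorphic off $E$. Thus $\partial U$ is defined off $E$ by termwise differentiation.*

(b) *Let $u$ be $C^1$ on an open analytic arc. If the restriction of $u+U$ to the arc has a local minimum at $z_0\notin E$, then its termwise derivative along the arc vanishes at $z_0$.*

(c) *Around any point $\alpha$ there are circles $|z-\alpha|=\rho$, disjoint from $E$ and with $\rho\to0$, on which $(z-\alpha)f(z)\to a(\alpha)$ uniformly.*

*Proof.* Condition (W) implies $\sum a(x)^{1/2}<\infty$. It also lets us choose summable weights $b(x)>0$ on the poles such that $b(x)\log(2+1/a(x))\to\infty$. Put
$$p=\sum b(x)\mathcal G(\cdot,x),\qquad E=\{p=\infty\}.$$
The set $E$ is polar. The compact set $\{p\le M\}$ is a fine neighbourhood of every point where $p<M$. On it, $\mathcal G(z,x)\le M/b(x)$, and hence
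$$|z-x|\ge c_M\,a(x)^{1/4}$$
for all poles $x$. So the series for $f$ converges uniformly there, which proves (a). We also get $\sum a(x)|z_0-x|^{-2}<\infty$ for $z_0\notin E$.

For (b), choose the coordinate so that the arc is real. For all $\zeta\ne0$ and $\epsilon>0$,
$$\frac1\epsilon\int_0^\epsilon\Big|\log|1+t/\zeta|-\operatorname{Re}(t/\zeta)\Big|\,dt\le C\frac{\epsilon^2}{|\zeta|^2}.$$
Apply this with $\zeta=\pm(z_0-x)$ and sum. If $s$ is the termwise derivative, the mean increase of $u+U$ over the segment from $z_0$ to $z_0\pm\epsilon$ is $\pm s\epsilon/2+o(\epsilon)$. Both means are nonnegative, so $s=0$.

For (c), take $\alpha=0$. On $|z|=\rho$ we have
$$|zf(z)-a(0)|^{1/2}\le\sum_{x\ne0}a(x)^{1/2}\Big(\frac{\rho}{|\rho-|x||}\Big)^{1/2}.$$
The mean of each term over $\rho\in[\epsilon,2\epsilon]$ is at most $Ca(x)^{1/2}$ and tends to zero with $\epsilon$. By dominated convergence, the mean of the sum tends to zero. Almost every circle avoids $E$, since polar sets have length zero. ∎

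## 5. Rigidity for flat and Siegel metrics

Consider one of two situations.

* **Flat case.** $\Omega=\mathbb C^n$, $\Lambda$ is a lattice, and $\kappa(\tau)=|\tau|^2$.
* **Siegel case.** $\Omega$ is a Siegel upper half-space, $\Lambda$ is a discrete group of symplectic automorphisms acting freely, and $\kappa(\tau)=-c\log\det\operatorname{Im}\tau$ with $c>0$.

**Theorem 8.** *Let $X$ be a compact Riemann surface and $Y$ the complement of a finite set. Let $\iota:Y\to\Lambda\backslash\Omega$ be proper, holomorphic and nonconstant. Regard $\omega=\iota^*dd^c\kappa$ as a measure on $X$. Suppose that $F\ge0$ and*
$$dd^cF=\omega-\sum a(x)\delta_x\quad\text{on }X,$$
*where $a\ge0$ is summable and satisfies (W). Then the zero set of $F$ is polar.*

The idea is to treat $z$ and $\bar z$ as independent variables in the equations $\partial F=\bar\partial F=0$. A nonpolar zero set forces the two equations to share a branch. That branch cannot approach a pole of $F$ except far from the diagonal, and this contradicts the maximum principle.

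*Proof.* Suppose the zero set is nonpolar. Take $E$ from Lemma 7, and add to it $X\setminus Y$ and the critical points of $\iota$. The form $\eta=\partial F$ is defined off $E$. By Lemma 7(b), it vanishes at the zeros of $F$ outside $E$.

**Step 1: polarization.** In the two cases, put
$$\Phi(\tau,\tau')=\tau\cdot\overline{\tau'},\qquad\text{respectively}\qquad\Phi(\tau,\tau')=-c\log\det\frac{\tau-\overline{\tau'}}{2i}.$$
This function is holomorphic in $\tau$, antiholomorphic in $\tau'$, and equal to $\kappa$ on the diagonal. Calabi's diastasis
$$D(\tau,\tau')=\kappa(\tau)+\kappa(\tau')-2\operatorname{Re}\Phi(\tau,\tau')$$
is symmetric, nonnegative, zero on the diagonal, and invariant under the diagonal action of $\Lambda$. It is proper in $\tau'$, locally uniformly in $\tau$. In the invariant metric,
$$|\partial_\tau D|\le C\sqrt D\quad\text{(flat)},\qquad|\partial_\tau D|\le C\quad\text{(Siegel)}.\tag{7}$$
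In the flat case these claims follow from $D=|\tau-\tau'|^2$. In the Siegel case, move $\tau$ to the origin of the bounded model. There $D=-c\log\det(1-Z'\overline{Z'})$ and $\partial_\tau D=-c\operatorname{tr}(\overline{Z'}\,dZ)$, with $Z'$ bounded.

Let $\widetilde Y$ be a connected component of $Y\times_{\Lambda\backslash\Omega}\Omega$. It is a Galois covering of $Y$ and maps properly to $\Omega$. We pull everything back to $\widetilde Y$ without changing notation. On pairs $(z,w)\in\widetilde Y^2$ with $z,w\notin E$, consider the equations
$$\partial_zD(z,w)=\eta(z),\tag{A}$$
$$\partial_wD(z,w)=\eta(w).\tag{B}$$
In local coordinates they read
$$\Phi_z(z,w)=f(z),\qquad\Phi_w(w,z)=f(w),$$
where $f\,dz=\partial\kappa-\eta$. The function $f$ is a holomorphic function plus a series as in Lemma 7(a), so it is finely holomorphic off $E$. If $F(z)=0$ and $z\notin E$, then $(z,z)$ satisfies both equations.

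**Step 2: a circle that solutions cannot meet.** Since $d:=\sum a(x)=\omega(X)>0$, there is a point $\alpha$ with $a(\alpha)>0$. Let $t$ be a coordinate centred at $\alpha$. Choose $G$ on $X$ with $dd^cG=\omega-d\delta_\alpha$.

Choose a nonpolar set $Z$ of zeros of $F$, disjoint from $E$ and relatively compact in $Y\setminus\{\alpha\}$. Choose a constant $A$ with $2G+A\ge1$ on $Z$, and put
$$P(z,w)=G(z)+G(w)-D(z,w)+A .$$
The function $G-\kappa$ is harmonic away from $\alpha$. So, away from $\alpha$, $P$ is locally the real part of a holomorphic function of $(z,\bar w)$.

By Lemma 7(c), there are arbitrarily small circles $\gamma=\{|t|=\rho\}$, disjoint from $E$, on which
$$|\eta/dt|\ge a(\alpha)/(4\rho).$$
Put $B=\{|t|<\rho\}$ and $R=1/\rho$. Suppose $z\in\gamma$ and $D(z,w)\le R$. In the flat case, (7) gives $|\partial_zD/dt|\le C\rho^{-1/2}$. In the Siegel case, (7) and the Ahlfors–Schwarz lemma on a punctured disc give
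$$|\partial_zD/dt|\le \frac{C}{\rho\log(1/\rho)}.$$
Both bounds are $o(1/\rho)$.

Also $G\le d\log\frac1\rho+C$ outside $B$, because $G$ is subharmonic off $\alpha$ and $G+d\log|t|$ is subharmonic near $\alpha$. We can therefore fix $\rho$ so small that:

1. no solution of (A) and (B) with $D\le R$ has $z\in\gamma$ or $w\in\gamma$;
2. $P(z,w)<0$ whenever $z,w\notin B$ and $D(z,w)\ge R/2$;
3. $Z\cap\overline B=\emptyset$.

Let $T$ be the set of solutions of (A) and (B) with $z,w\notin E\cup B$ and $D\le R$. Define
$$\psi(z)=\sup\big(\{0\}\cup\{P(z,w):(z,w)\in T\}\big).$$
This function descends to $Y$ and is bounded. It is $0$ on $B$ and at least $1$ on $Z$.

We shall show that $\psi$ is finely subharmonic off a polar set. By (F3), it then agrees off a polar set with a subharmonic function on the compact surface $X$, which must be constant. Since $B$ and $Z$ are nonpolar, this is the desired contradiction.

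**Step 3: branches of (A).** Fix $z_0\notin E$. The antiholomorphic function $w\mapsto\Phi_z(z_0,w)$ on the connected surface $\widetilde Y$ is nonconstant, because
$$\Phi_{z\bar w}(z_0,z_0)=\kappa_{z\bar z}(z_0)>0.$$
It therefore takes the value $f(z_0)$ only finitely often on the compact set $D(z_0,\cdot)\le R$.

Apply Weierstrass preparation at these points. For $(z,\xi)$ near $(z_0,f(z_0))$, all solutions of $\Phi_z(z,w)=\xi$ with $D\le R$ lie in finitely many discs. In each disc, the solutions of this equation are the roots of a monic polynomial in $\bar w$ with coefficients holomorphic in $(z,\xi)$.

Substitute $\xi=f(z)$ on a small fine domain containing $z_0$. By (F2), the finely holomorphic functions on that domain form an integral domain. Take the squarefree part of each polynomial over its fraction field. Outside the countable set where a denominator or a discriminant vanishes, the roots are simple. There they are, finely locally, finely holomorphic functions of $z$.

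By (F1), we conclude the following. Every point outside a certain polar set lies in a fine domain $V$, disjoint from $E$, on which there are finitely many finely antiholomorphic solutions $w_j(z)$ of (A). These include all solutions with $D\le R$.

**Step 4: subharmonicity.** Fix such a $V$. Discard any branch that is constant with value in $E$. For the other branches, remove the polar sets $w_j^{-1}(E)$ from $V$, which remains a fine domain.

Along each branch, both sides of $\Phi_w(w_j(z),z)=f(w_j(z))$ are finely antiholomorphic in $z$. So (B) holds either identically or on a countable set. In the second case, remove that set from $V$ and discard the branch.

On what remains of $V$, the function $\psi$ is the maximum of $0$ and the functions
$$\psi_j(z)=\begin{cases}\max(0,P(z,w_j(z)))&\text{if }z,w_j(z)\notin B\text{ and }D(z,w_j(z))\le R,\\0&\text{otherwise.}\end{cases}$$

Let $z_1\in V$. If $D(z_1,w_j(z_1))>R/2$, then $\psi_j=0$ on a fine neighbourhood of $z_1$, by property 2. Otherwise $D(z,w_j(z))<R$ on a fine neighbourhood of $z_1$. By property 1, neither $z_1$ nor $w_j(z_1)$ lies on $\gamma$. So on a smaller fine neighbourhood, $\psi_j$ is either identically zero or the positive part of the real part of a finely holomorphic function.

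In every case $\psi_j$ is finely subharmonic near $z_1$. By (F1) and (F3), $\psi$ is finely subharmonic off a polar set. ∎

## 6. Proofs of Theorems 1 and 2

In each case we check tameness and exclude alternative (II) of Theorem 5.

### Néron–Tate heights

At a finite place, the canonical metric on the abelian variety differs from a model metric by a series $\sum_{n\ge0}4^{-n}u\circ[2]^n$. Here $u$ is bounded and Lipschitz, and it vanishes at almost all places. Since $[2]$ is Lipschitz, the series is Hölder. At an archimedean place the metric is smooth, with positive translation-invariant curvature.

The pulled-back height is thus tame, and the flat case of Theorem 8 excludes (II). This proves Theorem 1(a).

### Faltings heights

We use the standard description in [FC, Chapter V]. A power of the Hodge bundle extends to an ample line bundle on the minimal compactification of $\mathcal A_g$ over $\mathbb Z$. With its natural metric, it gives a positive multiple of the stable Faltings height, up to an additive constant. Let $L$ be its pullback to $X$. The metrics at finite places come from a model, so they are Lipschitz.

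Let $X'\to X$ be the finite covering obtained by adding a level $3$ structure. Let $\Sigma$ be a finite Galois-stable set containing its branch points and the points outside the given open subset.

Near a point of $X'(\mathbb C)$ with coordinate $q$, the function $\varphi_v$ is a smooth function plus $-c\log\det\operatorname{Im}\tau(q)$. Here $\tau(q)$ is a suitable period matrix, of the form $\frac{N\log q}{2\pi i}+\text{holomorphic}$, and
$$C^{-1}\le\det\operatorname{Im}\tau(q)\le C(\log1/|q|)^g.$$
This gives (T1) and shows that the curvature has no mass on $\Sigma$.

The function $\log\det\operatorname{Im}\tau$ has bounded gradient in the Siegel metric. The Ahlfors–Schwarz lemma therefore gives $|d\varphi_v|\le C|dq/q|$. On $X$ this yields $|\nabla\varphi_v|\le C/d_v(\cdot,\Sigma)$, which implies (T2).

If (II) held, we could pull $F$ back to a component of $X'(\mathbb C)$. This preserves (W) and the nonpolarity of the zero set. The part of that component lying over $\mathcal A_g$ maps properly to the Siegel quotient of level $3$. This contradicts Theorem 8 and proves Theorem 1(b).

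*Remark.* Only one archimedean curvature form was used. The proof applies to every tame height whose curvature at one archimedean place is as in Theorem 8. An example is the canonical bundle of a curve of genus at least two, with any model and with the Arakelov or the Poincaré metric.

### Heights on the projective line

Suppose (II) holds for $h_g$, and let $Z$ be the zero set of the function $F$ constructed in Step 4 of Theorem 5. Put
$$f(z)=\sum_{x\in\mathbb C}\frac{a(x)}{z-x}.$$
This is finely holomorphic on the fine domain $\mathbb C\setminus E$, where we take $E$ invariant under conjugation. We have $f(\bar z)=\overline{f(z)}$. As distributions, $\partial f/\partial\bar z=\pi\sum a(x)\delta_x$, so $f$ determines $a$ on $\mathbb C$.

Let $z\in Z\setminus E$, and suppose $g$ is $C^1$ along an analytic arc through $z$ with tangent $\zeta$. Lemma 7(b) gives
$$\partial_\zeta g(z)=\operatorname{Re}(\zeta f(z)),\tag{8}$$
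where $\partial_\zeta$ is the real directional derivative.

**Proof of Theorem 1(c).** Take $g=\log^+|z|+\log^+|1-z|$ and $d=2$. We claim that $a$ is supported in $\{0,1,\infty\}$.

Suppose first that $Z$ has a nonpolar part off the circles $|z|=1$ and $|z-1|=1$. By (8), on a nonpolar set we have
$$f=\frac{\epsilon_0}z+\frac{\epsilon_1}{z-1}$$
for fixed $\epsilon_i\in\{0,1\}$. By (F2) this holds off a polar set, and the claim follows.

Otherwise, by the symmetry $z\mapsto1-z$, we may assume that $Z$ has a nonpolar part in an arc of $|z|=1$ on which $g=\epsilon\log|z-1|$, with $\epsilon\in\{0,1\}$. Put $f_1=f-\epsilon/(z-1)$. By (8), $zf_1(z)$ is real on a nonpolar subset of the circle. On that subset,
$$f_1(z)=z^{-2}f_1(1/z).$$
By (F2), this identity holds off a polar set. Comparing poles gives $a(x)=-a(1/x)$ for $x\ne0,1,\infty$. Since $a\ge0$, the claim follows again.

Now evaluate the formula of Lemma 6 at $e^{i\pi/3}$. It gives $0\le-b\le-\operatorname{ess}(h_g)$. But $\operatorname{ess}(h_g)>0$ by the theorem of Zhang and Zagier [Za]. So (II) is impossible. ∎

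For the two remaining cases we use the following observation.

> (∗) Suppose the curvature of $h_g$ is supported on a compact real interval $I$, and $g(x)=sx$ on $I$. Then (II) implies that $s=0$ and that $a$ is supported at $\infty$.

Indeed, $F$ is superharmonic on the connected set $\mathbb P^1(\mathbb C)\setminus I$. If it had a zero there, it would vanish almost everywhere. The curvature would then be atomic, contrary to the continuity of $g$. So $Z\subset I$. By (8), $f=s$ on a nonpolar set, and hence off a polar set. Thus $a=0$ on $\mathbb C$, and $s=f=0$.

**Proof of Theorem 1(d).** Let $G_I$ be the Green function of $I$ with pole at infinity. The integer Chebyshev height is $h_{G_I}$; its essential minimum is $-\log t_{\mathbb Z}(I)$, where $t_{\mathbb Z}(I)$ is the integer Chebyshev constant [QYa].

If (II) held, (∗) and Lemma 6 would give $G_I\ge\operatorname{ess}(h_{G_I})$ everywhere, and so $\operatorname{ess}(h_{G_I})\le0$. This contradicts the Hilbert–Fekete bound $t_{\mathbb Z}(I)\le(|I|/4)^{1/2}<1$. ∎

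### Proof of Theorem 2

We first express the trace problem through a tame height. Put
$$g(z)=\operatorname{Re}\big(z-\sqrt{z(z-8)}\big)+4G_{[0,8]}(z),$$
where the square root is asymptotic to $z$ at infinity. Then $g-4\log^+|z|$ is Hölder on the sphere, and $g$ is harmonic off $[0,8]$. On $[0,8]$ we have $g(x)=x$. For $x>8$,
$$(g(x)-x)'=\frac{8-x}{\sqrt{x(x-8)}}<0.$$
Hence $h_g(y)\le\operatorname{tr}(y)/\deg y$ for totally positive algebraic integers $y$.

Schur proved $\lambda_{\rm SSS}\ge\sqrt e>3/2$. Let $3/2<t<\lambda_{\rm SSS}$. By Smith's theorem [S], there are finitely many nonzero $P_i\in\mathbb Z[x]$ and numbers $b_i>0$ with
$$u(x):=t+\sum b_i\log|P_i(x)|\le x\qquad(x>0).$$
Integrate this against the equilibrium measure of $[0,8]$. That measure has mean $4$, and the interval has capacity $2$. We get
$$\sum b_i\deg P_i\le\frac{4-t}{\log2}<4.$$
The maximum principle off $[0,8]$ now gives $u\le g$ on $\mathbb C$. By the product formula, $h_g\ge t$ away from the roots of the $P_i$.

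Thus $\operatorname{ess}(h_g)=\lambda_{\rm SSS}$, and trace-minimizing sequences are small for $h_g$. By (∗) with $s=1$, alternative (II) fails. So (I) holds, and all small sequences have the same archimedean limit $\mu$.

**Existence.** Along a trace-minimizing sequence the first moments are bounded. So $\mu$ is a probability measure on $[0,\infty)$ with mean at most $\lambda_{\rm SSS}$. Moreover, the convergence holds for continuous test functions of logarithmic growth. Write $J(\sigma,\sigma')=\iint\log|z-w|\,d\sigma\,d\sigma'$. Integrality of resultants and discriminants, with upper semicontinuity, gives $\int\log|P|\,d\mu\ge0$ and $J(\mu,\mu)\ge0$.

**Uniqueness.** Let $\mu'$ satisfy the conditions of the theorem. By [BMQS, Theorem B], a conjugation-invariant probability measure with finite logarithmic moment and with $\int\log|P|\ge0$ for all nonzero $P\in\mathbb Z[x]$ is a limit of orbits of distinct algebraic integers, for continuous test functions of logarithmic growth. Along such a sequence for $\mu'$,
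$$h_g(y_n)\to\int g\,d\mu'\le\lambda_{\rm SSS}.$$
The sequence is therefore small, and $\mu'=\mu$.

**Energy.** Take $\overline Q$ from (I), of degree $q$, with $\ell(\overline Q)\le2q/M$. Its Green functions at the primes come from $\mathbb P^1_{\mathbb Z}$. By the product formula, $\overline Q/q$ therefore has height $h_u$, where
$$u(z)=b+\int\log|z-w|\,d\sigma(w).$$
Here $b$ is a constant and $\sigma$ is the archimedean curvature, a probability measure. The self-intersection of $\overline Q/q$ is $J(\sigma,\sigma)+2b$, which is nonnegative by nefness. Since $J(\mu-\sigma,\mu-\sigma)\le0$, evaluation along a trace-minimizing sequence gives
$$\frac2M\ge\int u\,d\mu=b+J(\mu,\sigma)\ge b+\frac{J(\sigma,\sigma)+J(\mu,\mu)}2\ge\frac{J(\mu,\mu)}2 .$$
Letting $M\to\infty$ gives $J(\mu,\mu)=0$. ∎

## 7. Proof of Theorem 3

### The upper edge

Let $\overline L$ be the Petersson line bundle of weight $12$ on $X(\Gamma)$, and put $d=\deg L$. Its height is $12h_F\circ j$ [BMR, §2], with essential minimum $\lambda=12\operatorname{ess}(h_F)$.

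By the product formula, a nonzero integral cusp form of weight $12k$ has sup norm at least $e^{-k\lambda}$. The sup norm and the Petersson norm differ by factors polynomial in $k$ [P, Proposition 3.2]. Hence $\nu_\Gamma$ is supported in $(-\infty,\lambda]$.

By §6, alternative (I) holds; it is unaffected by rescaling $L$. Fix $M$, and take $\beta$, $m$ and $\overline Q$ as in (I). Since $\overline Q$ is nef of positive degree, Zhang's arithmetic ampleness theorem applies ([Zh]; see also [Ba]). For large divisible $k$, it gives a basis of $H^0(X,kQ)$ consisting of functions $u$ with
$$\sum_vn_v\log\sup\big(|u|_ve^{-kg_{Q,v}}\big)\le o(k).$$

Let $\Delta$ now denote the discriminant form. Since $Q\le N_m$, the products
$$f=u\,s_m^{k/k_m}\Delta^{\lceil2\varepsilon_mk\rceil}$$
are $k\deg Q+O(1)$ linearly independent cusp forms.

The truncation changes the Petersson metric only near the cusps. There $\|\Delta\|_v\le C\,d_v(\cdot,\text{cusps})^{1/2}$, so the power of $\Delta$ compensates for this change. From (2) and $\overline Q\le\overline N_m+\beta$, we obtain for the original metric
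$$\sum_vn_v\log\sup\|f\|_v\le-k(\lambda-\beta-C\varepsilon_m)+o(k).$$

By Minkowski's theorem, some $K^\times$-multiple of $f$ is integral and satisfies this bound on $\log\sup\|f\|_v$ at every archimedean place, up to $O(1)$. Multiply these forms by a $\mathbb Z$-basis of $\mathcal O_K$ and let $k\to\infty$. This gives
$$\nu_\Gamma([\lambda-\beta-C\varepsilon_m,\lambda])\ge\frac{M\beta}{d(1+2\varepsilon_m)}.$$
Letting $m\to\infty$ yields $\nu_\Gamma([\lambda-\beta,\lambda])\ge M\beta/d$. In particular $\beta\le d/M$. Since $M$ is arbitrary, (a) follows.

### The law at level one

The lattice has basis $\Delta^kj^n$ for $0\le n<k$. Fix $0<t<3/\pi$ and put
$$y_t=\frac3{\pi t}>1,\qquad x_t=6+6\log\frac t{12}.$$

Suppose an integral form $f$ vanishes at the cusp to order at most $tk$. Its first nonzero Fourier coefficient has modulus at least one. Parseval's identity on the strip $y_t\le y\le y_t+1/k$ gives
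$$\|f\|_{\rm Pet}^2\ge c_tk^{-1}e^{-2kx_t}.$$
The forms vanishing to order greater than $tk$ span a space of dimension $(1-t)k+O(1)$. Therefore
$$\nu_\Gamma((x_t,\infty))\le1-t.\tag{9}$$

For the converse, regard $g=-\log(|\Delta|(4\pi y)^6)$ as a subharmonic function on the $j$-plane. Using the standard fundamental domain, define
$$V=\begin{cases}g,&y\le y_t,\\ g-6\big(y/y_t-1-\log(y/y_t)\big),&y\ge y_t.\end{cases}$$
Then $V\le g$. The function $V$ is $C^1$ across $y=y_t$ and harmonic above it, so it is subharmonic. At infinity,
$$V=(1-t)\log|j|+x_t+o(1).$$
Thus $(V-x_t)/(1-t)$ is the continuous logarithmic potential of a compactly supported probability measure.

Discretize that measure, and apply Hartogs' lemma and the maximum principle. This gives monic polynomials $P_n$ of degree $n$ with
$$\log|P_n|\le\frac n{1-t}(V-x_t)+o(n)$$
uniformly on $\mathbb C$. Since $V$ is invariant under conjugation, we may replace the coefficients of $P_n$ by their real parts.

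By [BMR, §3], $\min g=12h_F(0)=-8.98\ldots$. This exceeds $6-6\log4\pi=-9.18\ldots$, so $g\ge x_t$. Hence, uniformly for $n\le(1-t)k$,
$$\log|P_n|-kg\le-kx_t+o(k).$$
The left side is the logarithm of the pointwise Petersson norm of $\Delta^kP_n(j)$.

By rounding coefficients from the top down, choose $|c_{ni}|\le1/2$ so that $P_n+\sum_{i<n}c_{ni}P_i$ has integer coefficients. We obtain $(1-t)k+O(1)$ independent integral cusp forms of norm at most $e^{-kx_t+o(k)}$. Thus
$$\nu_\Gamma([x_t,\infty))\ge1-t.\tag{10}$$

Inequalities (9) and (10) hold for every $t<3/\pi$, and $x_t$ is continuous and strictly increasing in $t$. It follows that $\nu_\Gamma((-\infty,x_t])=t$, which is (b). ∎
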